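\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[Theorem]{Definition}
\newtheorem{readingconvention}[Theorem]{Reading Convention}
\newtheorem{ex}[Theorem]{Example}
\let\phi=\varphi
\def\T{{\sf T}}
\def\ZP{{\sf ZFC}_\Phi}
\def\PS{{\sf PS}_\Phi}
\def\N{\mathfrak N}
\def\W{\mathcal W}
\def\E{\mathrel{E}}
\def\cp{\mathrm{cp}}
\def\pw{\mathrm{pw}}
\def\Nat{\mathrm{Nat}}
\def\Sq{\mathrm{Sq}}
\def\WF{\mathrm{WF}}
\def\rank{\mathrm{rank}}
\def\res{{\upharpoonright}}

\title{The Provably Total Set-Recursive Functions of ZFC with Large Cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the provably total set-recursive-from-$\omega$ functions of {\sf ZFC} and of its extensions by a measurable, supercompact, extendible or $n$-huge cardinal, or by a rank-into-rank embedding. The bounds come from primitive recursive relativized ordinal notation systems, which are built from a hydra game and do not refer to provability. They are optimal, and they determine the proof-theoretic ordinals of these theories.
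\end{abstract}

\section{Introduction}
An ordinal analysis of a theory $\T$ describes, by an explicit recursive wellordering, the supremum $|\T|_{\Pi^1_1}$ of the recursive ordinals that $\T$ proves wellfounded. The subject began with Gentzen's work on arithmetic \cite{gentzen}. It now reaches fragments of $\Pi^1_2$-comprehension \cite{rathjen}, and Arai \cite{arai23} has announced an analysis of second-order arithmetic.

For theories as strong as {\sf ZFC}, the literature offers results of other kinds. Arai \cite{arai14} bounds the provably definable countable ordinals of {\sf ZF} by collapsing functions which are not recursive. Taranovsky \cite{taranovsky} proposes recursive notation systems whose strength is conjectural. Every sound recursively enumerable theory does have some recursive notation system, and even a relativized one \cite{AP}. But that system is obtained by adding up the orders which $\T$ proves wellfounded, so it describes $\T$ in terms of its own proofs.

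A relativized analysis gives more than an ordinal. Cook and Rathjen \cite{CR} used one to bound the provably total set functions of Kripke-Platek set theory {\sf KP}; see also \cite{jeon} for a functorial treatment of {\sf KP}. Aguilera, Fern\'andez and Joosten \cite{AFJ} observed that above {\sf KP} one should look at set-recursive functions. They posed the following question and answered it for {\sf KPl} and two of its subtheories.

\begin{question}\label{question}
Given a theory $\T$, which set-recursive-from-$\omega$ functions does it prove total?
\end{question}

We answer Question \ref{question} for large cardinal axioms that are given by finite diagrams of elementary embeddings. These include the axiom I3, which asserts that there is a nontrivial elementary embedding of some $V_\lambda$ into itself. To each diagram we assign linear orders $T_k(\theta)$, for $k<\omega$, which are primitive recursive in $\omega$ and the ordinal $\theta$. When they are wellordered, we put
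\[\Psi_k(\theta)=\omega\cdot\mathrm{otype}(T_k(\theta)),\qquad G_k(X)=L_{\Psi_k(\rank(X)+\omega)}(X).\]

\begin{Theorem}\label{main}
Let $\T$ be {\sf ZFC}, or {\sf ZFC} together with I3 or with the existence of a measurable, a supercompact, an extendible or an $n$-huge cardinal. More generally, let $\T$ be any of the theories $\ZP$ of Definition \ref{diagram}.
\begin{enumerate}
\item For each $k$, $\T$ proves that $T_k(\theta)$ is wellordered for all $\theta$. The functions $\Psi_k$ and $G_k$ are provably total set-recursive-from-$\omega$ functions of $\T$.
\item If $f$ is a provably total set-recursive-from-$\omega$ function of $\T$, then for some $k$
\[\T\vdash\forall X\,\big(f(X)\in G_k(X)\big).\]
\item Up to provable equality, the provably total set-recursive-from-$\omega$ functions of $\T$ are exactly the set functions primitive recursive in $\omega$ and some $\Psi_k$.
\item If $\T$ is $\Pi^1_1$-sound, then $|\T|_{\Pi^1_1}=\sup_k\Psi_k(\omega)$.
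\end{enumerate}
\end{Theorem}

The notations, defined in \S\ref{SectNotation}, are not terms for collapsing functions. They are finite battles against a hydra, in the spirit of Kirby and Paris \cite{KP} and Buchholz \cite{buchholz}. The heads of the hydra are labelled by tuples from a finite partial order, and a head can be replaced by a copy of a part of the hydra that has a lower label. An embedding $j$ enters through a rule which allows a label to be exchanged for its image under $j$. No quantified formula, axiom scheme or derivation occurs in the game.

In \S\ref{SectPS} we introduce a predicative theory $\PS$ whose formulas are invariant under these exchanges. In \S\ref{SectBattles} we turn a contradiction in $\PS$ into a strategy that keeps the hydra alive; this step takes the place of cut elimination. We embed $\ZP$ into $\PS$ in \S\ref{SectEmbedding} and deduce the upper bound in \S\ref{SectMain}. The well-ordering proof is in \S\ref{SectWO}.

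The battles are modelled on Coquand's debates \cite{coquand}. The well-ordering proof adapts Tait's method of computability predicates \cite{tait}, in the form used in Krivine's realizability for {\sf ZF} \cite{krivine}. Building models of large cardinal axioms from a bounded recursion with indiscernibility properties is a technique of Friedman \cite{friedman}. The passage from set recursion to wellorderings in \S\ref{SectMain} is a boundedness argument of the kind behind Van de Wiele's theorem \cite{VdW}.

\section{Preliminaries on Set Theory}
As in \cite{AFJ}, the hierarchy $L_\alpha(X)$ starts from $L_0(X)=TC(\{X\})$, and admissible sets are required to contain $\omega$. By theorems of Van de Wiele \cite{VdW} and Slaman \cite{slaman}, a total function is set-recursive-from-$\omega$ exactly when it is uniformly $\Sigma_1$-definable from $\omega$ over all admissible sets. We use the corresponding notion of provable totality from \cite{AFJ}.

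\begin{definition}\label{total}
A function $f$ is a \emph{provably total set-recursive-from-$\omega$ function} of $\T$ if its graph is defined by a formula $\exists y'\,B(X,y,y')$, where $B$ is $\Delta_0$ with parameter $\omega$, and $\T$ proves that every admissible set satisfies $\forall X\,\exists!y\,\exists y'\,B(X,y,y')$.
\end{definition}

We need three standard facts, for which see \cite{barwise}.
\begin{enumerate}
\item[(F1)] If a wellfounded relation belongs to an admissible set, then so does its rank function.
\item[(F2)] Let $\mathfrak M\vDash{\sf KP}$, and let its wellfounded part have height $\alpha$ and contain $\omega$ and $X$. Then $L_\alpha(X)$ is admissible, and $\mathfrak M$ computes $L_\beta(X)$ correctly for $\beta<\alpha$.
\item[(F3)] For every uncountable cardinal $\kappa$, the set $H_\kappa$ is a $\Sigma_1$-elementary substructure of $V$.
\end{enumerate}

\begin{definition}[Diagrams]\label{diagram}
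A \emph{diagram} $\Phi$ has finitely many set symbols, some of which are declared \emph{fixed}, finitely many map symbols, and a parameter $z$. Each map symbol $j$ comes with two set symbols, and we write $j:c\to d$. The diagram also has finitely many conditions of the following forms, where $j:c\to d$:
\[a\in b,\quad z\in a,\quad a\text{ is full},\quad j(a)=b,\quad j\res a=\mathrm{id},\quad j\res a\in d.\]
The condition ``$c$ is full'' must be present for each $j:c\to d$. Conditions of the last three forms must be accompanied by $a\in c$.

The set symbols range over transitive sets which contain $\emptyset$ and are closed under ordered pairs. Such a set is \emph{full} if it is $H_\kappa$ for an uncountable cardinal $\kappa$. The sentence $\Phi_n$ says that the fixed symbols have values such that, for every set $z$, the other symbols have values for which all conditions hold and each $j:c\to d$ is elementary for the first $n$ formulas of set theory. We put $\ZP={\sf ZFC}+\{\Phi_n:n<\omega\}$.
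\end{definition}

\begin{ex}\label{examples}
The empty diagram gives {\sf ZFC}. Each of the following diagrams has one map $j:c\to d$, and we omit the mandatory conditions.
\begin{enumerate}
\item \emph{A measurable cardinal:} $j(a)=b$ and $a\in b$.
\item \emph{I3:} the same, with $d$ the same symbol as $c$.
\item \emph{An $m$-huge cardinal:} $a_0\in\dots\in a_m$ are full, $j\res a_0=\mathrm{id}$, $j(a_i)=a_{i+1}$ for $i<m$, and $j\res a_m\in d$.
\item \emph{An extendible cardinal:} $a$ is fixed, $a$ and $d$ are full, $z\in c$, $j\res a=\mathrm{id}$, $j(a)=b$ and $a\in b$.
\item \emph{A supercompact cardinal:} $b$ is fixed, $a,b,d$ are full, $c\in b$, $z\in d$, $j\res a=\mathrm{id}$ and $j(a)=b$.
\end{enumerate}
For large $n$, the sentence $\Phi_n$ is equivalent over {\sf ZFC} to the axiom named. These are the usual characterizations by embeddings between sets \cite[\S\S5, 22--24]{kanamori}. In 1 and 3 one derives an ultrafilter from $j$, in 2 and 4 one restricts $j$ to a rank, and 5 is Magidor's characterization.
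\end{ex}

\section{The Ordinal Notation System}\label{SectNotation}
\begin{readingconvention}
A diagram $\Phi$ is fixed from now on. In this section we also fix $k<\omega$ and an ordinal $\theta$.
\end{readingconvention}

\subsection{Points and labels}
We name \emph{points} by the terms of a language with relation symbols $=$, $\prec$ and $A$ (ternary), constants $o,u,v,w$, and function symbols $\langle x,y\rangle$, $\cp(x,y)$ and $\pw(x)$. It also has a constant for each set symbol of $\Phi$, a function symbol $j$ and a constant $\hat\jmath$ for each map symbol, and a constant $\hat\jmath_a$ for each condition $j\res a\in d$. One may read $x\prec y$ as $x\in TC(y)$ and $A(f,x,y)$ as $(x,y)\in f$. Then $\cp(x,y)$ is a small copy of $y$ over $x$, and $\pw(x)$ bounds all such copies.

\begin{readingconvention}
Apart from the fixed set symbols, the symbols that come from $\Phi$ take an extra argument $z$, which we do not display. Every clause or guard that comes from $\Phi$ has the extra hypothesis $z\prec u$.
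\end{readingconvention}

We write $x\sqsubset y$ for $A(w,x,y)$, and $\vec x\prec y$ for the list of all $x_i\prec y$. A point $b$ is \emph{closed} if $o\prec b$ and if $x,y\prec b$ implies $\langle x,y\rangle\prec b$.

\begin{definition}[Clauses]\label{clauses}
The \emph{clauses} are the equality axioms and the following statements, written as finitely many disjunctions of literals.
\begin{enumerate}
\item The relation $\prec$ is a strict partial order. Pairing is injective, and $x,y\prec\langle x,y\rangle$. If $A(f,x,y)$ then $x,y\prec f$.
\item The points $u$ and $v$ are closed, and $u,w\prec v$. On the points below $u$, the relation $\sqsubset$ is a strict linear order extending $\prec$.
\item We have $x\prec\cp(x,y)\prec\pw(x)$, and $x\prec u$ implies $\pw(x)\prec u$.
\item Each set symbol is closed and lies below $u$. For $j:c\to d$ we have $\hat\jmath\prec u$ and
\[x\prec c\to j(x)\prec d,\qquad A(\hat\jmath,x,y)\leftrightarrow x\prec c\wedge y=j(x).\]
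\item Each condition of $\Phi$ contributes the statement to its right:
\[\begin{array}{l@{\qquad}l}
a\in b,\ \ z\in a,\ \ j(a)=b & a\prec b,\ \ z\prec a,\ \ j(a)=b\text{, respectively};\\
a\text{ is full} & x\prec a\to\cp(x,y)\prec a;\\
j\res a=\mathrm{id} & x\prec a\to j(x)=x;\\
j\res a\in d & \hat\jmath_a\prec d\ \text{ and }\ A(\hat\jmath_a,x,y)\leftrightarrow x\prec a\wedge y=j(x).
\end{array}\]
\end{enumerate}
\end{definition}

The clauses carry no large cardinal strength. They do not even say that $j$ preserves $\prec$. For the diagrams of Example \ref{examples} they can be satisfied in $V_{\omega^3}$, with $\cp(x,y)=\{x\}$ and with a map $j$ that moves finitely many points.

\begin{definition}[Labels and links]
A \emph{label} is a tuple $(\ell;t_0,\dots,t_n)$, where $\ell\le k$ and the $t_i$ are terms. Its \emph{depth} is $\ell$ and its \emph{shape} is $(\ell,n)$.

The \emph{public} atoms are $x=y$, $x=o$, $x=\langle y,y'\rangle$, $x\prec y$ and $A(f,x,y)$, where all arguments are variables. A \emph{link} from the shape $(\ell,n)$ to the shape $(\ell',n')$ is a set $D(\vec x,\vec y)$ of public literals in $x_0,\dots,x_n,y_0,\dots,y_{n'}$ such that
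\begin{enumerate}
\item $D$ contains $x_i\prec x_0$ and $y_i\prec y_0$ for all $i\geq1$, and
\item either $D$ contains $y_0\prec x_0$, or $D$ contains $y_0=x_0$ and $\ell'<\ell$.
\end{enumerate}
\end{definition}

\subsection{Hydras}
\begin{definition}[Hydras]
A \emph{hydra} is a finite sequence of entries. Each entry carries a \emph{stamp} $(\xi,t)$, where $\xi<\theta\cdot\omega$ and $t$ is a term. There are three kinds of entries.
\begin{enumerate}
\item A \emph{fact} consists of a literal.
\item A \emph{head} consists of a label.
\item A \emph{graft} consists of a previously constructed hydra $g$ that ends in a head, a label of the same shape as that head, and a finite set of literals. The terms of the label are the first variables not introduced by earlier grafts of the sequence.
\end{enumerate}
An entry may only use variables introduced by itself or by earlier grafts. The variables inside $g$ are local to $g$.

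The \emph{owner} of a graft is the hydra $g$. The \emph{owner} of a head of $h$ is the initial segment of $h$ which ends with that head. The \emph{ledger} of $h$ is the set of literals in its facts and grafts; it does not include the ledgers of the owners of the grafts. A hydra is \emph{legal} unless its ledger contains a literal together with its negation, or the negations of all literals in an instance of a clause.
\end{definition}

Let $g$ end in a head with label $(\ell;\vec r\,)$, let $g'$ end in a head of shape $(\ell',n')$, and let $D$ be a link between the two shapes. Then $g[D,g']$ is the result of replacing the last head of $g$ by a graft with the same stamp, with owner $g'$, label $(\ell';\vec y\,)$ and literals $D(\vec r,\vec y\,)$. Here $\vec y$ lists the new variables.

\begin{definition}[Exchanges]\label{exchanges}
Let $\sim_h$ be the least equivalence relation on labels which contains each of the following pairs whose guard is included in the ledger of $h$.
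\[\begin{array}{ll@{\qquad}l}
\text{(X1)} & (\ell;\dots,s,\dots)\sim(\ell;\dots,t,\dots) & \text{guard: } s=t;\\
\text{(X2)} & (\ell;u,\vec t\,)\sim(\ell;v,\vec t\,) & \text{guard: } \vec t\prec u;\\
\text{(X3)} & (\ell;r,\vec t\,)\sim(\ell;\cp(s,r),\vec t\,) & \text{guard: } \vec t\prec s,\ s\prec r;\\
\text{(X4)} & (\ell;c,\vec t\,)\sim(\ell;d,j(\vec t\,))\text{ for }j:c\to d & \text{guard: } \vec t\prec c.
\end{array}\]
\end{definition}

\begin{definition}[Moves]
A hydra $h$ has three kinds of moves.
\begin{enumerate}
\item A \emph{question} is given by an atomic formula $\alpha$. Its two results are $h$ followed by the fact $\alpha$, and $h$ followed by the fact $\neg\alpha$.
\item A \emph{growth} is given by a label. Its result is $h$ followed by a head with this label.
\item A \emph{bite} is given by heads or grafts $e,e'$ of $h$, labels $(\ell;\vec s\,)$ and $(\ell';\vec t\,)$ which are $\sim_h$-equivalent to the labels of $e$ and $e'$, and a link $D$ between their shapes such that $D(\vec s,\vec t\,)$ is included in the ledger. Its result is $g[D,g']$, where $g$ and $g'$ are the owners of $e$ and $e'$.
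\end{enumerate}
A question or growth also specifies the stamp $(\xi',t')$ of the new entry. If $h$ is nonempty and its last stamp is $(\xi,t)$, then either $\xi'<\xi$, or else $\xi'=\xi$ and the ledger of $h$ contains $t'\sqsubset t$.
\end{definition}

Informally, the hydra chooses the moves, Hercules gives legal answers to her questions, and he wins when she cannot move. A notation records a finite part of a battle, played against all of his possible answers at once.

\subsection{The relativized notation system}
\begin{definition}[Ordinal notation system]
A \emph{pack} is a finite set of legal hydras. A \emph{round} on a pack assigns a move to each of its members, and it leads to the pack of all legal results of these moves. In particular, the empty pack admits the empty round. Let $T_k(\theta)$ be the tree of finite sequences of rounds that start from the pack whose only member is the empty hydra.

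A round is determined by the increasing list of the ordinals in its stamps and by a natural number which codes the rest. We compare rounds first by this number and then lexicographically by the list. We give $T_k(\theta)$ the resulting Kleene-Brouwer order.
\end{definition}

All the conditions above are decided by inspecting finite objects and comparing ordinals. Hence $\theta\mapsto T_k(\theta)$ is a primitive recursive set function of $\theta$ and $\omega$, and $T_k(\omega)$ is a primitive recursive order. The order $T_k(\theta)$ is a wellorder exactly when the tree has no infinite branch. In that case the rank $\rho$ of the root satisfies
\begin{equation}\label{rootrank}
\omega\cdot(\rho+1)\le\Psi_k(\theta).
\end{equation}

\section{The system \texorpdfstring{$\PS$}{PS}}\label{SectPS}
\begin{readingconvention}\label{data}
In \S\S\ref{SectPS}--\ref{SectEmbedding} we fix an arithmetical formula $\chi(Z)$ and two binary relations $<_0$ and $<_1$, given by arithmetical formulas with the set parameter $Z$.

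The \emph{number language} has symbols for $0,1,+,\cdot,<,Z,<_0,<_1$, finitely many Skolem functions, and a binary relation symbol $\Sq$. Using the Skolem functions, we fix finitely many universal sentences without $\Sq$, the \emph{arithmetical axioms}, with two properties. They imply the basic axioms of arithmetic, $\chi(Z)$, and the definitions of $<_0$ and $<_1$. They hold in an expansion of $(\mathbb N,Z)$ whenever $\chi(Z)$ is true.
\end{readingconvention}

The theory $\PS$ has a sort of points and a sort of numbers. Besides the two languages above, it has predicates $x\E y$ and $\Nat(m,y)$. The \emph{inner formulas} are built from these predicates, public atoms and atoms of the number language, using connectives and quantifiers of both sorts. We obtain $\phi^b$ from $\phi$ by restricting all point quantifiers to points $\prec b$.

An inner formula $\phi(x_0,\dots,x_n)$ is \emph{bounded} if all its point quantifiers are restricted to $\prec x_0$ and $x_0$ is never an argument of $E$ or $\Nat$. Formulas may have free number variables, which we usually do not display.

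Put $\bar0=o$ and $\overline{i+1}=\langle\bar i,\bar i\rangle$, and code tuples by iterated pairing. If $\phi(x,\vec p\,)$ is the $i$th inner formula, we write
\[[x\prec b:\phi(x,\vec p\,)]\quad\text{for the term}\quad\langle\bar i,b,\vec p\,\rangle.\]
This term lies below every closed point that lies above $b$ and $\vec p$.

\begin{definition}
The axioms of $\PS$ are the following.
\begin{enumerate}
\item[(P1)] The clauses.
\item[(P2)] The arithmetical axioms, and the statement that $\Sq$ is the graph of an infinite $<_1$-descending sequence.
\item[(P3)] $x\E y\to x\prec y$, and for each inner formula $\phi$,
\[x\E[x\prec b:\phi(x,\vec p\,)]\ \leftrightarrow\ x\prec b\wedge\phi^b(x,\vec p\,).\]
\item[(P4)] $\Nat(n,y)\leftrightarrow(\forall x\E y)(\exists m<n)\,\Nat(m,x)\wedge(\forall m<n)(\exists x\E y)\,\Nat(m,x)$.
\item[(P5)] For each bounded formula $\phi$ and each exchange $(\ell;\vec s\,)\sim(\ell;\vec t\,)$ in Definition \ref{exchanges}, the guard implies $\phi(\vec s\,)\leftrightarrow\phi(\vec t\,)$.
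\item[(P6)] For each inner formula $\phi$ and all $\vec p\prec v$, if $\{x\prec v:\phi^v(x,\vec p\,)\}$ is nonempty then it has a $\sqsubset$-minimal element. If $\{m:\phi^v(m,\vec p\,)\}$ is nonempty, then it has a $<$-minimal element and a $<_0$-minimal element.
\end{enumerate}
\end{definition}

\section{From refutations to battles}\label{SectBattles}
In this section we show that if $\PS$ is inconsistent, then the hydra can survive as long as she is supplied with a $<_1$-descending sequence.

\subsection{Systems and their rules}
\begin{definition}
A \emph{system} is a finite set of new predicates $K(\vec m,x_0,\dots,x_n)$. Each has a \emph{depth} $\ell_K$, and hence a shape $(\ell_K,n)$, and finitely many \emph{options} $(\delta,K')$. Here $K'(\vec n,\vec y\,)$ belongs to the system, and $\delta$ is the conjunction of a link from the shape of $K$ to that of $K'$ and of some number literals in $\vec m,\vec n$.
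\end{definition}

The intended meaning of $K$ is
\begin{equation}\label{kernel}
K(\vec m,\vec x\,)\ \leftrightarrow\ \neg\bigvee_{(\delta,K')}\exists\vec n\,\exists\vec y\,\big(\delta\wedge K'(\vec n,\vec y\,)\big).
\end{equation}
When we describe an option, we leave the literals required of a link implicit.

We call $K^*$ a \emph{minimizer} of $K$ if it has the same arguments as $K$ and a single option $(\delta,K)$, where $\delta$ says that one distinguished argument has decreased and the others are unchanged. The decrease is expressed by $n_1<m_1$, by $n_1<_0m_1$, or by $A(x_1,y_2,x_2)\wedge y_2\prec x_0$. We call the last possibility the \emph{point case}. We write $K[e]$ and $K^*[e]$ to display the distinguished argument.

A system has the following rules. Each lists its hypotheses on the left and a finite set of alternatives on the right, with $\bot$ standing for no alternatives.
\begin{enumerate}
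\item[(R1)] $\Rightarrow\alpha\mid\neg\alpha$, for each atom $\alpha$ of the point language or the number language.
\item[(R2)] $\alpha,\neg\alpha\Rightarrow\bot$. Also $\neg L_1,\dots,\neg L_r\Rightarrow\bot$, whenever $L_1\vee\dots\vee L_r$ is a clause or comes from the clausal form of a universal axiom about numbers. These axioms are the equality axioms, the arithmetical axioms, and the statements that $\Sq$ is single-valued and descending.
\item[(R3)] $\Rightarrow\exists m\,\Sq(n,m)$.
\item[(R4)] $K(\vec m,\vec s\,),\,\text{guard}\Rightarrow K(\vec m,\vec t\,)$, for each exchange between $\vec s$ and $\vec t$, in either direction. Also $K(\vec m,\vec x\,),\,\vec m=\vec n\Rightarrow K(\vec n,\vec x\,)$.
\item[(R5)] The rule with no hypotheses whose alternatives are $K(\vec m,\vec x\,)$ and, for each option $(\delta,K')$ of $K$, the formula $\exists\vec n\,\exists\vec y\,(\delta\wedge K'(\vec n,\vec y\,))$.
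\item[(R6)] $K(\vec m,\vec x\,),\,\delta,\,K'(\vec n,\vec y\,)\Rightarrow\bot$, for each option $(\delta,K')$ of $K$.
\item[(R7)] $K[e]\Rightarrow\exists e'\,(K[e']\wedge K^*[e'])$, for each minimizer $K^*$ of $K$. In the point case the first two point arguments are $v$ and $w$, and we add $e\prec v$ to the hypotheses and $e'\prec v$ to the conclusion.
\end{enumerate}
Rules (R5) and (R6) together express \eqref{kernel}.

\begin{Lemma}\label{system}
For each finite subtheory $S$ of $\PS$ there is a system such that every model of its rules can be expanded to a model of $S$.
\end{Lemma}
\begin{proof}
Let $\phi_i$, for $i\in I$, be the formulas whose instance of (P3) lies in $S$. Let $\varepsilon(x_0,x_1)$ be
\[\bigvee_{i\in I}\exists b,\vec p\prec x_0\,\big(x_0=\langle\bar i,b,\vec p\,\rangle\wedge x_1\prec b\wedge\phi_i^b(x_1,\vec p\,)\big).\]
We can write this as a bounded formula, because $\prec$ is transitive and the components of a pair lie below it. Let $\nu(n,x_0)$ be the right side of (P4) for $y=x_0$, with $x\E x_0$ replaced by $x\prec x_0\wedge\varepsilon(x_0,x)$. This formula is bounded too.

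Consider $\varepsilon$, $\nu$, the bounded formulas whose instance of (P5) lies in $S$, the formulas $\phi^{x_0}$ whose instance of (P6) lies in $S$, and all their subformulas. We write them with $\neg,\vee,\exists$, and regard each subformula as a formula in all variables in whose scope it lies. For each such $\phi$ we introduce predicates $\bar K_\phi$ and $K_\phi$, of depths $2|\phi|$ and $2|\phi|+1$, where $|\phi|\geq1$ is the length of $\phi$. We also introduce $K_\top(x_0)$, of depth $0$ and without options.

The only option of $K_\phi$ is $\bar K_\phi$ at the same arguments. The options of $\bar K_\phi$ are as follows.
\begin{itemize}
\item For $\phi=\neg\psi$, take $\bar K_\psi$ at the same arguments. For $\phi=\psi\vee\psi'$, take $K_\psi$ and $K_{\psi'}$ at the same arguments.
\item For $\phi=(\exists y\prec x_0)\,\psi$ or $\phi=\exists n\,\psi$, take $K_\psi$ at the same arguments and one new one.
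\item For a public atom or number atom $\phi$, take $K_\top(x_0)$ and include $\phi$ in $\delta$.
\item For $\phi=x_a\E x_b$, take $K_\varepsilon(x_b,x_a)$. For $\phi=\Nat(t,x_b)$, take $K_\nu(t,x_b)$.
\end{itemize}
In the last item $b\neq0$, so the first point decreases. In all other cases the depth decreases. Thus the required links exist. Finally, for each instance of (P6) in $S$ we add a minimizer of the corresponding predicate $K_\phi$, of greater depth. For this we arrange the variables of $\phi$ suitably, with an unused variable $x_1$ to receive $w$ in the point case.

Given a model of the rules, define $x\E y$ as $x\prec y\wedge K_\varepsilon(y,x)$, and define $\Nat$ as $K_\nu$. Induction on $\phi$ and \eqref{kernel} show that $K_\phi\leftrightarrow\phi$ and $\bar K_\phi\leftrightarrow\neg\phi$ whenever $x_1,\dots,x_n\prec x_0$. The cases of $E$ and $\Nat$ hold by definition.

For $\phi=\varepsilon$ this gives the instances of (P3), since pairing is injective and the $\bar i$ are distinct. For $\phi=\nu$ it gives (P4). The instances of (P5) and (P6) follow from (R4) and (R7), and (P1) and (P2) follow from (R1)--(R3).
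\end{proof}

A \emph{refutation} is a finite tree whose nodes carry finite sets of literals, with the empty set at the root. Each node applies an instance of a rule whose hypotheses it carries, using terms in the variables introduced so far. It has one child for each alternative. The child carries in addition the literals of that alternative, with new variables for the existential quantifiers. Thus the leaves apply (R2) or (R6).

\begin{Lemma}\label{refutation}
If the rules of a system have no model, then they have a refutation.
\end{Lemma}
\begin{proof}
This is the usual completeness of dynamical proofs \cite{CLR}. Suppose that there is no refutation. Apply all instances of the rules in a fair order, each time choosing an alternative from which there is still no refutation. The literals collected in this way define a structure on the set of terms. By (R1), (R2) and (R4), equality is a congruence on it, and the quotient is a model of the rules.
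\end{proof}

\subsection{The Boundedness Theorem}
\begin{Theorem}[Boundedness]\label{boundedness}
Suppose that $\PS$ is inconsistent. Then there is $k$ such that {\sf ZFC} proves the following. Assume that $\chi(Z)$ holds, that $<_0$ and $<_1$ are wellfounded, that $\theta\geq\omega$ exceeds all $<_0$-ranks, and that $T_k(\theta)$ is wellordered. Then all $<_1$-ranks are less than $\Psi_k(\theta)$.
\end{Theorem}
\begin{proof}
By compactness and Lemmas \ref{system} and \ref{refutation}, some system has a refutation. Fix one, and let $k$ be the greatest depth in the system. From here on we argue in {\sf ZFC}. Interpret the number language, except for $\Sq$, in $\mathbb N$ so that the arithmetical axioms hold.

We describe how the hydra follows the refutation. She keeps a finite $<_1$-descending sequence $\sigma$, shared by the whole pack. A literal $\Sq(n,m)$ or $\neg\Sq(n,m)$ counts as true if $\sigma(n)$ is defined and is, respectively is not, equal to $m$. True literals remain true when $\sigma$ is extended.

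She also keeps private notes, which are not part of the notation. Each head and graft receives a \emph{mark} $(K,\vec m)$, where $K$ has the shape of the entry and $\vec m$ consists of natural numbers. We say that $h$ \emph{holds} $K(\vec m,\vec t\,)$ if it has an entry with mark $(K,\vec m)$ whose label is $\sim_h(\ell_K;\vec t\,)$.

A \emph{position} for $h$ consists of a node of the refutation and a substitution of terms of $h$ and natural numbers for its variables. After the substitution,
\begin{itemize}
\item the point literals of the node must be in the ledger of $h$,
\item its number literals must be true, and
\item $h$ must hold its $K$-atoms.
\end{itemize}
At a node that applies (R7), the position also has a \emph{candidate} $e$ such that $h$ holds $K[e]$ and, in the point case, the ledger contains $e\prec v$. On arrival at the node, the candidate is the one in the hypothesis of the rule.

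The notes satisfy the following invariant. Each head records the position at which it was grown, and this is a position for the part of the hydra before that head. The owner of each graft carries notes of the same kind, and its last head has the same mark as the graft.

Suppose that a legal hydra $h$ has such notes and a position. We give a move all of whose results again have notes and a position. It depends on the rule applied at the node.

\emph{Case 1: (R1) for a point atom.} She asks this question. Each result moves to the corresponding child.

\emph{Case 2: (R1) for a number atom, (R3) or (R4).} She asks the idle question $o=o$ and moves to a child. For (R1) she takes the true alternative, and for (R3) she substitutes $\sigma(n)$ for the new variable. This requires at most one value of $\sigma$. For (R4), $h$ already holds the conclusion.

\emph{Case 3: (R5) for $K(\vec m,\vec t\,)$.} She grows a head with label $(\ell_K;\vec t\,)$ and mark $(K,\vec m)$, and moves to the child with the alternative $K(\vec m,\vec t\,)$.

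\emph{Case 4: (R7), with candidate $e$.} She grows a head for $K^*[e]$ in the same way, and moves to the child with $e$ substituted for $e'$.

\emph{Case 5: (R2).} This cannot occur, because $h$ is legal and the number literals of the node are true.

\emph{Case 6: (R6).} Here $h$ holds $K(\vec m,\vec s\,)$ and $K'(\vec n,\vec t\,)$, through entries with owners $g$ and $g'$. The number literals of $\delta$ are true of $\vec m,\vec n$. If $D$ is the link in $\delta$, then the ledger includes $D(\vec s,\vec t\,)$. So she can bite, with result $g[D,g']$. She marks the new graft $(K',\vec n)$.

We must find a position for the result. The last head of $g$ has mark $(K,\vec m)$ and some label $(\ell_K;\vec r\,)$. The ledger of $g[D,g']$ includes $D(\vec r,\vec y\,)$, and this hydra holds $K'(\vec n,\vec y\,)$. She returns to the position recorded at the head.

If the head was grown in Case 3, she moves to the child for the option $(\delta,K')$, substituting $\vec n$ and $\vec y$ for its new variables. If it was grown in Case 4, then $K$ is a minimizer of $K'$. So $\delta$ supplies a value $e'$ below the old candidate and says that the other arguments are unchanged. By (X1), the new hydra holds $K'[e']$. She stays at the same node, with $e'$ as the new candidate.

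\emph{Stamps.} At a node of height $q$ she uses the stamp $(\theta\cdot q,o)$, except in Case 4. There she uses $(\theta\cdot q,e)$ in the point case. Otherwise she uses $(\theta\cdot q+\xi,o)$, where $\xi<\theta$ is the rank of $e$ in $<$ or $<_0$. These stamps are permitted. Indeed, either the last entry received its stamp at a node of greater height, or it is the graft which has just lowered the candidate.

\emph{Ranks.} We prove the following by induction on $\gamma$. Suppose that all hydras in the pack at a node of $T_k(\theta)$ have notes and positions relative to $\sigma$, and that the last term of $\sigma$ has $<_1$-rank at least $\omega\cdot\gamma$. Then the node has rank at least $\gamma$.

Let $\gamma'<\gamma$. The pack is finite, so the moves above need $\sigma$ only up to some finite length, which is known in advance. We can extend $\sigma$ to that length while keeping the rank of its last term at least $\omega\cdot\gamma'$. The moves then form a round, and by the induction hypothesis it leads to a node of rank at least $\gamma'$. This completes the induction.

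The empty hydra has a position at the root of the refutation, relative to any sequence of length one. So if $\rho$ is the rank of the root of $T_k(\theta)$, no number has $<_1$-rank $\omega\cdot(\rho+1)$ or more. The theorem follows from \eqref{rootrank}.
\end{proof}

\section{Embedding \texorpdfstring{$\ZP$}{ZFC} into \texorpdfstring{$\PS$}{PS}}\label{SectEmbedding}
We fix a model of $\PS$ and build a model of $\ZP$ from it. For a point $b$, let $M_b$ be the structure for the inner language whose points are those $\prec b$ and whose numbers are all the numbers. By (P5), $M_u$ is an elementary substructure of $M_v$. For each $j:c\to d$, the map $j:M_c\to M_d$ is elementary.

Below, \emph{definable} means definable with parameters in $M_u$. By (P6) and the clauses on $\sqsubset$, we have $\prec$-induction on $M_u$ and induction on numbers for definable properties. The \emph{extension} of $y$ is $\{x:x\E y\}$, and $y$ \emph{codes} the relation $\{(x,x'):\langle x,x'\rangle\E y\}$.

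\subsection{Comprehension and reflection}
\begin{Lemma}\label{separation}
\begin{enumerate}
\item For finitely many inner formulas $\phi$ and points $\vec p\prec u$, there is a closed $b$ with $\vec p\prec b\prec u$ such that each $\phi^b$ agrees with $\phi^u$ on $M_b$.
\item If $a\prec u$, then every definable subset of $M_a$ is the extension of a point of $M_u$. Every definable binary relation on $M_a$ is coded by a point of $M_u$.
\end{enumerate}
\end{Lemma}
\begin{proof}
1. The point $u$ witnesses in $M_v$ that some closed point above $\vec p$ reflects the formulas $\phi$. By elementarity, $M_u$ contains such a point.

2. Let the subset be defined by $\phi(x,\vec p\,)$, and take $b$ as in 1 above $a$ and $\vec p$. Then $[x\prec b:x\prec a\wedge\phi(x,\vec p\,)]$ has the right extension. For relations, note that all pairs from $M_a$ lie below a closed point of $M_u$.
\end{proof}

An inner formula is $\Sigma_1$ if it consists of existential point quantifiers followed by a formula whose point quantifiers all have the form $\exists x\prec y$ or $\forall x\prec y$.

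\begin{Lemma}\label{copies}
Let $c$ be a set symbol that $\Phi$ declares full.
\begin{enumerate}
\item If $a\prec u$, then every definable subset of $M_a$ is the extension of $[x\prec a:x\E y']$ for some $y'\prec\pw(a)$. If $a\prec c$, we may take $y'\prec c$.
\item $M_c$ is a $\Sigma_1$-elementary substructure of $M_u$.
\end{enumerate}
\end{Lemma}
\begin{proof}
1. Let the subset be the extension of $y$. We apply (P5) to the exchange (X3) between $\langle a,y\rangle$ and $\cp(a,\langle a,y\rangle)$. The bounded formula ``$x_0$ is a pair'' shows that the latter point has the form $\langle a',y'\rangle$. The bounded formula
\[\exists a'',y''\prec x_0\,\big(x_0=\langle a'',y''\rangle\wedge x_1\E y''\big)\]
shows that $x\E y\leftrightarrow x\E y'$ for all $x\prec a$. The bounds on $y'$ follow from the clauses for $\cp$.

2. Suppose that a $\Sigma_1$ formula $\phi(\vec p\,)$ holds in $M_u$, where $\vec p\prec c$. Choose $a$ with $\vec p\prec a\prec c$, and $b$ above $a$ and the witnesses. By (X3), the formula $\phi^{b'}(\vec p\,)$ holds for $b'=\cp(a,b)$. Since $b'\prec c$, there are witnesses in $M_c$.
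\end{proof}

\subsection{The axioms of {\sf ZFC}}
A relation $Q$ is a \emph{bisimulation} if, whenever $Q(x,y)$, each $x'\E x$ is $Q$-related to some $y'\E y$ and conversely. Let $x\approx y$ if some bisimulation coded in $M_u$ relates $x$ and $y$. This is a $\Sigma_1$ definition.

The restriction of a bisimulation to any $M_a$ is a bisimulation. So by Lemma \ref{separation}, $\approx$ is the largest definable bisimulation. It is therefore an equivalence relation, and
\begin{equation}\label{bisim}
x\approx y\ \leftrightarrow\ (\forall x'\E x)(\exists y'\E y)\,x'\approx y'\ \wedge\ (\forall y'\E y)(\exists x'\E x)\,x'\approx y'.
\end{equation}

Let $\N$ consist of the classes $|x|$ of the points $x\prec u$ modulo $\approx$. Put $|x|\in|y|$ if $x\approx x'$ for some $x'\E y$. For $b\prec u$, let $U_b$ be the class of $[x\prec b:x=x]$. It is a transitive set of $\N$ whose elements are the $|x|$ with $x\prec b$.

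\begin{Lemma}\label{zfc}
$\N\vDash{\sf ZFC}$. The number sort is definably isomorphic to the natural numbers of $\N$, and under this isomorphism $Z$ and $\Sq$ belong to $\N$.
\end{Lemma}
\begin{proof}
Extensionality is \eqref{bisim}, and Foundation follows by $\prec$-induction. By Lemma \ref{separation}.2, every definable subclass of a set of $\N$ is a set of $\N$. In particular, Separation holds. Any two sets belong to some $U_b$, which gives Pairing and Union. For Collection take $U_b$, where $b$ is given by Lemma \ref{separation}.1.

For Power Set, let $b\prec u$ be closed and above $a$ and $\pw(a)$. A subset $Y$ of $|a|$ is determined by $\{x\E a:|x|\in Y\}$, a definable subset of $M_a$. So $Y\in U_b$ by Lemma \ref{copies}.1.

For Choice, let $a\prec u$. The point $[q\prec u:\exists x,y\,(q=\langle x,y\rangle\wedge A(w,x,y))]$ lies in $M_v$ and codes $\sqsubset$ on $M_u$. Hence, by (P6), $M_v$ satisfies that some coded relation linearly orders $M_a$ so that each extension which meets $M_a$ has a least element in $M_a$. The same holds in $M_u$. We wellorder $U_a$ in $\N$ by comparing least representatives.

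For Infinity, let $b\prec u$ be closed. By induction on $n$ there is $y\prec b$ with $\Nat(n,y)$: start with $[x\prec o:x\neq x]$, and pass from $y$ to $[x\prec\langle y,y\rangle:x\E y\vee x=y]$. A second induction, using \eqref{bisim}, shows that these $y$ determine a unique class $\iota(n)$. By (P4), the elements of $\iota(n)$ are the $\iota(m)$ with $m<n$. The range of $\iota$ is a definable subclass of $U_b$, so it is a set. It is a nonempty ordinal with no largest element and no limit element, so it is $\omega^\N$. By induction, $\iota$ preserves $+$ and $\cdot$. The images of $Z$ and $\Sq$ are definable subclasses of sets, and so they belong to $\N$.
\end{proof}

\subsection{The large cardinal axiom}
\begin{Lemma}\label{large}
$\N\vDash\Phi_n$ for every $n$.
\end{Lemma}
\begin{proof}
Let $|z|$ be a value of the parameter, where $z\prec u$. We interpret each set symbol $c$ as $U_c$. For a fixed symbol this does not depend on $z$.

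The unordered pair of $|x|$ and $|y|$ is the class of $[q\prec\langle x,y\rangle:q=x\vee q=y]$. So their ordered pair is the class of a term $\mathrm{op}(x,y)$ built from $x$, $y$ and $o$ by pairing. As $c$ is closed, $U_c$ contains $\emptyset$ and is closed under ordered pairs. Likewise $a\prec b$ implies $U_a\in U_b$, and $z\prec a$ implies $|z|\in U_a$.

\emph{Full sets.} Let $c$ be declared full, and let $x\prec c$. We show that $U_c$ contains every $Y=|y|$ whose transitive closure has size at most $\max(\mathrm{card}\,TC(|x|),\aleph_0)$ in $\N$. It follows that $U_c$ is a nonempty union of sets $H_{\mu^+}$ with $\mu$ infinite, and so it is full.

By Lemma \ref{copies}.2 there is a closed $a$ with $x\prec a\prec c$. The set $U_a$ includes $\omega$ and $TC(|x|)$. So $\N$ has a surjection $F:U_a\to TC(\{Y\})$. Choose $x^*\prec a$ with $F(|x^*|)=Y$. By Lemma \ref{copies}.1, some $r\prec c$ codes the relation $F(|x_1|)\in F(|x_2|)$ on $M_a$.

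Relate $x_1\prec a$ to $y_1\prec\langle y,y\rangle$ when $F(|x_1|)=|y_1|$. This is a bisimulation between the relation coded by $r$ and the relation $E$. It is coded in $M_u$, and it relates $x^*$ to $y$. The existence of a coded bisimulation of this kind which relates $x^*$ to some point is a $\Sigma_1$ property of $r$ and $x^*$. So one of them relates $x^*$ to a point $y'\prec c$. By $\prec$-induction, it relates $x_1\prec a$ to $y_1$ only if $F(|x_1|)=|y_1|$. Hence $Y=|y'|\in U_c$.

\emph{Embeddings.} Let $j:c\to d$. By Lemma \ref{copies}.2, the definition of $\approx$ is absolute for $M_c$, so $M_c$ satisfies \eqref{bisim}. By elementarity, the relation defined by the same formula in $M_d$ satisfies \eqref{bisim} too. By $\prec$-induction it agrees with $\approx$.

Thus $U_c$ and $U_d$ are interpreted in $M_c$ and $M_d$ by the same formulas. It follows that $J(|x|)=|j(x)|$ is a well-defined map $U_c\to U_d$ which preserves each formula of set theory. It is definable from $\hat\jmath$, so $J\in\N$.

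\emph{The remaining conditions.} The map $j$ preserves $o$ and pairing. Hence $j(a)=b$ implies $J(U_a)=U_b$. If $j$ fixes all points below $a$, then $J\res U_a$ is the identity.

Finally, suppose that $\Phi$ contains $j\res a\in d$. Each point of $M_c$ lies below a closed point of $M_c$, so the same holds for $M_d$. Take a closed $b$ with $\hat\jmath_a\prec b\prec d$. Then
\[[q\prec b:\exists x,y\,(A(\hat\jmath_a,x,y)\wedge q=\mathrm{op}(x,y))]\]
lies below $d$, and its class is $J\res U_a$.
\end{proof}

\subsection{The Embedding Theorem}
\begin{Theorem}\label{embedding}
If $\ZP\vdash\forall Z\subseteq\omega\,\big(\chi(Z)\wedge\WF(<_0)\to\WF(<_1)\big)$, then $\PS$ is inconsistent.
\end{Theorem}
\begin{proof}
A model of $\PS$ would give $\N\vDash\ZP$, by Lemmas \ref{zfc} and \ref{large}. By (P2), $\N$ satisfies $\chi(Z)$ and contains an infinite $<_1$-descending sequence. Every set of natural numbers in $\N$ is definable, so $\N\vDash\WF(<_0)$ by (P6). This contradicts the hypothesis.
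\end{proof}

\section{The total set-recursive-from-\texorpdfstring{$\omega$}{omega} functions of \texorpdfstring{$\ZP$}{ZFC}}\label{SectMain}
\begin{Theorem}\label{upper}
Let $f$ be a provably total set-recursive-from-$\omega$ function of $\ZP$, and let $B$ be as in Definition \ref{total}. Then there is $k$ such that $\ZP$ proves the following: for every $X$, if $T_k(\rank(X)+\omega)$ is wellordered, then there are $y,y'\in G_k(X)$ with $B(X,y,y')$.
\end{Theorem}
\begin{proof}
Let $\chi(Z)$ say that $Z$ codes a countable model $\mathfrak M$ of {\sf KP} with Infinity, its satisfaction relation, and two elements $X$ and $\gamma$ such that
\[\mathfrak M\vDash\gamma\text{ is an ordinal}\ \wedge\ \neg\exists y,y'\in L_\gamma(X)\,B(X,y,y').\]
Let $<_0$ be the membership relation of $\mathfrak M$ on the elements of $(TC(\{X\})\cup\omega)^{\mathfrak M}$. Let $<_1$ be its membership relation on the elements of $(\gamma+1)^{\mathfrak M}$. These definitions are arithmetical in $Z$.

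We check the hypothesis of Theorem \ref{embedding}, arguing in $\ZP$. Suppose that $\chi(Z)$ holds and that $<_0$ is wellfounded, but $<_1$ is not. Then $\omega$ and $X$ lie in the wellfounded part of $\mathfrak M$, and $\gamma$ lies above all ordinals of that part. Let $\alpha$ be its height. By (F2), $L_\alpha(X)$ is admissible, so it contains $y,y'$ with $B(X,y,y')$. These belong to $L_\gamma(X)$ in the sense of $\mathfrak M$, a contradiction.

So $\PS$ is inconsistent. Let $k$ be given by Theorem \ref{boundedness}, and argue again in $\ZP$. The existence of a counterexample $X$ to the present theorem is a $\Sigma_1$ statement. By (F3), if there is a counterexample, then there is a hereditarily countable one.

For such an $X$, put $\theta=\rank(X)+\omega$ and $\gamma=\Psi_k(\theta)$. Let $Z$ code a countable admissible set containing $X$ and $\gamma$. Then $\chi(Z)$ holds, both relations are wellfounded, and all $<_0$-ranks are below $\theta$. But $\gamma$ has $<_1$-rank $\Psi_k(\theta)$, which contradicts Theorem \ref{boundedness}.
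\end{proof}

\section{The well-ordering and totality proofs}\label{SectWO}
In this section we fix $k$ and argue in $\ZP$ that $T_k(\theta)$ has no infinite branch. A branch mentions only countably many ordinals, and the rules depend only on their order. So we may assume that $\theta$ is countable.

Let $\W$ be the least set of legal hydras with the following property: a legal hydra belongs to $\W$ whenever each of its moves has a result in $\W$. These are the hydras that Hercules can defeat. By induction on $\W$, no infinite sequence of rounds starts from a pack that meets $\W$. It therefore suffices to show that the empty hydra belongs to $\W$.

\subsection{Computability predicates}
We interpret the public atoms in $V$. The constant $o$ is $\emptyset$, pairing is the ordered pair, $x\prec y$ means $x\in TC(y)$, and $A(f,x,y)$ means $(x,y)\in f$.

\begin{definition}\label{computability}
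For $\ell\le k$ and sets $\vec a=a_0,\dots,a_n$, let $R(\ell;\vec a\,)$ be the set of hydras $g$ that end in a head of shape $(\ell,n)$ and have the following property. Whenever $D$ is a link from $(\ell,n)$ to a shape $(\ell',n')$, the literals $D(\vec a,\vec b\,)$ are true, and $g'\in R(\ell';\vec b\,)$, we have $g[D,g']\in\W$.
\end{definition}

By the definition of a link, this is a recursion on $(\rank(a_0),\ell)$ in which $\vec b$ ranges over tuples from $TC(\{a_0\})$. So $R$ is a total $\Sigma_1$ function of its arguments and of a hereditarily countable parameter $\mathbf p$, which lists the hydras, the links, the grafting operation and $\W$. The definition does not mention $u$, $v$, $\cp$ or any embedding. This allows us to choose them after $R$, so that they preserve it.

Call a transitive set $U$ \emph{good} if it contains $\mathbf p$, is closed under ordered pairs and finite sequences, and satisfies that $R$ is total. A good set computes $R$ correctly on its elements. Every full set is good, by (F3).

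\begin{Lemma}\label{definability}
For each $\ell\le k$ there is a formula $\rho_\ell$ such that, for every good $U$, every finite sequence $\vec a$ from $U$ and every hydra $g$,
\[g\in R(\ell;U,\vec a\,)\quad\text{iff}\quad U\vDash\rho_\ell(g,\vec a,\mathbf p).\]
\end{Lemma}
\begin{proof}
We use induction on $\ell$ in the metatheory. The tuples $(\ell';\vec b\,)$ in Definition \ref{computability} are of two kinds. If $b_0\in U$, then $\vec b\in U$, and $U$ computes $R(\ell';\vec b\,)$. Otherwise $b_0=U$, the other $b_i$ lie in $U$, and $\ell'<\ell$. In that case we use $\rho_{\ell'}$.

It remains to express the truth of $D$ over $U$. Public atoms about elements of $U$ are absolute. Among those which have $U$ itself as an argument, the true ones are exactly $U=U$, $a\prec U$ and $A(U,a,a')$ for $a,a'\in U$. This description is the same for all good $U$.
\end{proof}

\begin{Lemma}\label{interpretation}
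The interpretation of the public atoms extends to a model of the clauses, on some $V_\zeta$, in which each exchange with a true guard preserves the value of $R$.
\end{Lemma}
\begin{proof}
Choose $n$ so large that a map from a full set to a transitive set which is elementary for the first $n$ formulas has the following properties: it fixes $H_{\omega_1}$ pointwise, it commutes with the formation of finite sequences, its target is good, and it preserves $\rho_0,\dots,\rho_k$ in both directions. The number $n$ depends only on $k$.

Choose values of the fixed symbols which witness $\Phi_n$. By the Reflection Theorem there are $\beth$-fixed points $\gamma<\gamma'<\zeta$ with two properties. First, $V_\gamma$ and $V_{\gamma'}$ agree with $V$ on $\rho_0,\dots,\rho_k$. Second, $V_\gamma$ contains the fixed values and, for each $z\in V_\gamma$, witnesses for the remaining symbols.

Put $u=V_\gamma$ and $v=V_{\gamma'}$; both are full. Let $w$ be a wellorder of $V_\gamma$ which refines the ordering by rank. For $z\in V_\gamma$, interpret the symbols from $\Phi$ by a choice of witnesses in $V_\gamma$. Here $\hat\jmath$ and $\hat\jmath_a$ are the graphs of $j$ and $j\res a$. Values not yet specified for these symbols are $\emptyset$. By Lemma \ref{definability}, the exchanges (X2) and (X4) preserve $R$. So does (X1).

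For $x\in V_\zeta$ let $\mu=\max(\mathrm{card}\,TC(x),\aleph_0)$, and put $\pw(x)=H_{\mu^+}$. If $x\notin TC(y)$, put $\cp(x,y)=\{x\}$. Otherwise take a $\Sigma_1$-elementary substructure of $V$, of size $\mu$, which includes $TC(\{x,\mathbf p\})\cup\{y\}$. Let $\cp(x,y)$ be the image of $y$ under its transitive collapse.

In both cases $x\prec\cp(x,y)\in H_{\mu^+}$. So $\cp(x,y)$ belongs to every full set that contains $x$. The collapse fixes $\mathbf p$, all hydras, and all $\vec a\prec x$. Both $g\in R(\ell;y,\vec a\,)$ and its negation are $\Sigma_1$, so (X3) preserves $R$. All clauses now hold by construction.
\end{proof}

\subsection{The well-ordering proof}
Fix the model of Lemma \ref{interpretation}. Let $h$ be a hydra, and let $\eta$ assign elements of $V_\zeta$ to the variables introduced by its grafts. We call $(h,\eta)$ \emph{sound} if the ledger of $h$ is true under $\eta$, and if the owner of each head or graft with label $(\ell;\vec t\,)$ belongs to $R(\ell;\eta(\vec t\,))$.

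\begin{Lemma}\label{sound}
If $(h,\eta)$ is sound, then $h\in\W$.
\end{Lemma}
\begin{proof}
If $(\xi,t)$ is the last stamp of $h$, give $(h,\eta)$ the value $(\xi,\eta(t))$. Order these values lexicographically, using the wellfounded relation $w$ in the second coordinate. Give the empty hydra a value above all others. We argue by induction on the value.

The ledger of $h$ is true in a model of the clauses, so $h$ is legal. For the same reason, a question or a growth lowers the value. We show that every move of $h$ has a result in $\W$.

\emph{Case 1: a question.} The result with the true answer is sound under $\eta$. It belongs to $\W$ by the induction hypothesis.

\emph{Case 2: a growth.} Let the result be $h'$ and the new label $(\ell;\vec t\,)$. We first show that $h'\in R(\ell;\eta(\vec t\,))$. Suppose that $D(\eta(\vec t\,),\vec b\,)$ is true and that $g'\in R(\ell';\vec b\,)$. The hydra $h'[D,g']$ consists of $h$ followed by one graft. It is sound under the extension of $\eta$ which sends the new variables to $\vec b$, and it has the same value as $(h',\eta)$. So it belongs to $\W$ by the induction hypothesis, as required.

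Hence $(h',\eta)$ is sound. A second use of the induction hypothesis gives $h'\in\W$.

\emph{Case 3: a bite.} Let it be given by owners $g,g'$, labels $(\ell;\vec s\,)$ and $(\ell';\vec t\,)$, and a link $D$. The guards in the ledger are true. So soundness and Lemma \ref{interpretation} give $g\in R(\ell;\eta(\vec s\,))$ and $g'\in R(\ell';\eta(\vec t\,))$. The literals $D(\eta(\vec s\,),\eta(\vec t\,))$ are true as well. Hence $g[D,g']\in\W$ by Definition \ref{computability}.
\end{proof}

\begin{Theorem}\label{wellordering}
For every $k$, $\ZP$ proves that $T_k(\theta)$ is wellordered for all $\theta$. Moreover, $\Psi_k$ and $G_k$ are provably total set-recursive-from-$\omega$ functions of $\ZP$.
\end{Theorem}
\begin{proof}
The empty hydra is sound, so it belongs to $\W$ by Lemma \ref{sound}. This proves the first claim.

For the second, extend $\Psi_k$ by $0$ to sets that are not ordinals. An admissible set which contains $\theta$ contains $T_k(\theta)$. By (F1), it also contains the isomorphism of $T_k(\theta)$ with an ordinal. This gives a $\Sigma_1$ definition of $\Psi_k$ that is total in every admissible set. The claim for $G_k$ follows by $\Sigma$-recursion.
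\end{proof}

\section{Conclusions}
We can now combine the two halves of the analysis.

\begin{proof}[Proof of Theorem \ref{main}]
By Example \ref{examples}, it suffices to treat $\T=\ZP$. Item 1 is Theorem \ref{wellordering}. Item 2 follows from it and Theorem \ref{upper}.

These two theorems also show that $f(X)$ is provably the unique $y\in G_k(X)$ such that $\exists y'\in G_k(X)\,B(X,y,y')$. So $f$ is primitive recursive in $\omega$ and $\Psi_k$. Conversely, by $\Sigma$-recursion in admissible sets, the functions of Definition \ref{total} are closed under the schemes of primitive recursion. This proves item 3.

For item 4, $\T$ proves that a primitive recursive order of type $\Psi_k(\omega)$ is wellfounded. Hence $\Psi_k(\omega)\le|\T|_{\Pi^1_1}$ for each $k$. Conversely, let $<_1$ be a recursive order which $\T$ proves wellfounded. Apply Theorems \ref{embedding} and \ref{boundedness} with $\chi$ trivial, $<_0$ empty and $\theta=\omega$. By soundness, $<_1$ and $T_k(\omega)$ are wellfounded, so the order type of $<_1$ is at most $\Psi_k(\omega)$.
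\end{proof}

The argument includes a consistency proof in Gentzen's format. Suppose that $\ZP$ is inconsistent. Then Theorem \ref{embedding} applies with $\chi$ trivial, $<_0$ empty and $<_1$ the reverse order on $\mathbb N$. With $\sigma(n)=n$, the strategy in the proof of Theorem \ref{boundedness} produces a primitive recursive descending sequence in some $T_k(\omega)$. In particular, if ${\sf ZFC}+\mathrm{I3}$ is inconsistent, then the hydra can survive forever in one of the games for Example \ref{examples}.2.

Two matters are left open. We have no normal form for $T_k(\theta)$ in terms of collapsing functions, so we cannot compare $\Psi_k$ for small $k$ with the functions of \cite{AFJ,CR}. We also do not know diagrams that express inaccessible or Woodin cardinals exactly. For those theories, Theorem \ref{main} gives only the upper bounds inherited from stronger axioms.

\end{document}
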